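# A Structure Theorem for Strongly Stationary Random Fields in All Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider random fields on $\mathbb Z^d$ whose law is invariant under translations and dilations. We show that, conditionally on its nilfactor, such a field can be written as
$$X_v=F_v\big((\xi_A)_{A\ni v}\big),$$
where the $\xi_A$ are independent random variables indexed by the proper rational affine subspaces. This extends theorems of Jenvey and Frantzikinakis from $d=1$ to every dimension.

## 1. Introduction

A random field $X=(X_v)_{v\in\mathbb Z^d}$ with values in a compact metric space $K$ is called *strongly stationary* if
$$(X_{x+nv})_{v\in\mathbb Z^d}\ \overset{\text{law}}{=}\ (X_v)_{v\in\mathbb Z^d}\qquad\text{for all }x\in\mathbb Z^d,\ n\in\mathbb N. \tag{1.1}$$

The notion comes from the work of Furstenberg and Katznelson on the density Hales–Jewett theorem [12]. Averaging over dilations turns any stationary field into a strongly stationary one. It therefore suffices to prove multiple recurrence for these fields, which raises the problem of determining their structure (see [9, Sections 1.1 and 3.2]).

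For $d=1$ the problem was solved in two steps. Jenvey [17] proved that an ergodic strongly stationary process is independent. Frantzikinakis [9] removed the ergodicity assumption. He showed that the coordinates are conditionally independent over an inverse limit of nilsystems, so that almost every ergodic component is the product of such a limit and a Bernoulli system. This description later played a role in the work of Frantzikinakis and Host on Sarnak's conjecture [10].

Both statements fail for $d\ge2$. Let $a_j,b_j,c_j$ be independent and uniform in $\mathbb R/\mathbb Z$. The fields
$$X_{(x,y)}=a_x+b_y+c_{x+y}\qquad\text{and}\qquad X_{(x,y)}=a_y+xb_y \tag{1.2}$$
are strongly stationary and weakly mixing, and neither is independent.

The one-dimensional proof does not carry over either. It would require a description of the characteristic factors for commuting transformations in arbitrary directions. After passing to an extension, such descriptions were obtained by Austin [2, 3] and Host [14] for linearly independent directions, and by Austin [4] for three directions in the plane; see also Leng [18] and Ziegler [22]. The work closest to ours is [3], which finds a pattern of conditional independence in the self-joining attached to a simplex. Frączyk and Machado [8] classify the random subsets of $\mathbb Z^d$, $d\geq 3$, that are invariant under $\mathrm{SL}_d(\mathbb Z)\ltimes\mathbb Z^d$, a symmetry which excludes examples like (1.2). We know of no previous structure theorem under (1.1) for any $d\ge2$.

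A *flat* is a non-empty affine subspace of $\mathbb Q^d$ other than $\mathbb Q^d$ itself. The *nilfactor* of a system is the join of its Host–Kra factors (see Section 2.2). Our main result says that all dependence beyond the nilfactor is carried by flats.

**Theorem A.** *Let $X$ be a strongly stationary field on $\mathbb Z^d$ and let $\mathcal N$ be the nilfactor of its shift action. Let $(\xi_A)$ be independent uniform variables in $[0,1]$, indexed by the flats. Then almost every conditional law of $X$ given $\mathcal N$ is the law of a field of the form*
$$\Big(F_v\big((\xi_A)_{A\ni v}\big)\Big)_{v}\qquad\text{with }F_v\text{ Borel}. \tag{1.3}$$
*Moreover, every sub-$\sigma$-algebra of $\sigma(X)$ with this property contains $\mathcal N$.*

When $d=1$ the flats are points, and Theorem A is the conditional independence proved in [9]. In general (1.3) resembles the representation of exchangeable arrays due to Aldous [1] and Hoover [13], with flats in place of rows and columns. We also obtain the following extensions of the one-dimensional results.

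**Corollary 1.1.** *Let $X$ be a strongly stationary field on $\mathbb Z^d$.*

*(i) If the shift action is ergodic, then the law of $X$ itself has the form (1.3). In particular, if $S\subset\mathbb Z^d$ is finite and no affine hyperplane contains more than $m$ of its points, then*
$$\mathbb E\prod_{v\in S}|f_v(X_v)|\le\prod_{v\in S}\|f_v(X_0)\|_{L^m}$$
*for all bounded Borel functions $f_v$.*

*(ii) If the shift by each non-zero vector is ergodic, then the $X_v$ are independent.*

*(iii) For each $v\neq0$, the Pinsker factor of the shift by $v$ is the nilfactor of that shift.*

Our second result shows that the dependence carried by a flat has nilpotent structure along that flat. To state it, extend $X$ to $\mathbb Q^d$: for finite $S\subset\mathbb Q^d$, give $(X_v)_{v\in S}$ the law of $(X_{qv})_{v\in S}$, where $q$ is a common denominator. By (1.1) this defines a probability measure $\mu$ on $\Omega=K^{\mathbb Q^d}$.

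An *arrangement* is a finite, possibly empty, union of flats. Its *components* are the maximal flats contained in it. For $S\subset\mathbb Q^d$, let $\mathcal F(S)$ be the $\sigma$-algebra generated by the coordinates in $S$. For an arrangement $C$, put
$$P_C\Phi=\mathbb E\big(\Phi\mid\mathcal F(C^c)\big),\qquad C^c=\mathbb Q^d\setminus C.$$
Let $\mathcal H_C$ be the space of $\Phi\in L^2(\mu)$ such that $P_B\Phi=0$ for every flat $B$ containing a component of $C$, and $P_B\Phi=\Phi$ for every other flat $B$.

**Theorem B.** *There is an orthogonal decomposition $L^2(\mu)=\bigoplus_C\mathcal H_C$ over all arrangements. If $V\neq0$ is a linear subspace of $\mathbb Q^d$ and $\mathcal N_V$ is the nilfactor of the action of $V\cap\mathbb Z^d$ on $(\Omega,\mu)$, then*
$$L^2(\mathcal N_V)=\bigoplus_{C:\ C+V=C}\mathcal H_C .$$

The dependence of $F_v$ on $v$ in (1.3) cannot be dropped. If one function of the variables $(\xi_{v+V})_V$ served for all $v\in\mathbb Z^2$, then each row would be exchangeable, and this is false for the second field in (1.2). Thus our theorems describe the dependence structure of strongly stationary fields but do not parametrize their laws; see Question 1.

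### 1.1. Proof strategy

We make no attempt to describe the characteristic factors mentioned above. We only use the way they intersect, which is governed by the concatenation theorem of Tao and Ziegler [20].

The maps $v\mapsto x+nv$ are indexed by $(x,n)\in\mathbb Z^{d+1}$, and $X_{x+nv}$ is constant in the direction $(-v,1)$. This gives an auxiliary $\mathbb Z^{d+1}$-system, in which every flat corresponds to a subgroup. Using dual functions and dilation invariance, we identify $P_C$ with the projection onto a join of characteristic factors of this system. Concatenation then yields a Markov property.

**Theorem 1.2.** *For all arrangements $C,C'$ we have $P_CP_{C'}=P_{C\cup C'}$.*

Repeated concatenation also identifies what remains when more and more flats are removed. Say that a flat $A$ is *$V$-invariant* if $A+V=A$.

**Theorem 1.3.** *For every linear subspace $V\ne0$ we have $\mathcal N_V=\bigcap_C\mathcal F(C^c)$, where $C$ ranges over the arrangements with no $V$-invariant component.*

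Theorem 1.2 gives a representation (1.3) conditionally on the field outside an arrangement. We let the arrangement grow and apply Theorem 1.3 with $V=\mathbb Q^d$. It then remains to show that laws of the form (1.3) are closed under weak limits.

**Structure of the paper.** Section 2 collects background. Theorem 1.2 is proved in Section 3, Theorems 1.3 and B in Section 4, and Theorem A in Section 5. Section 6 treats eigenvalues and proves Corollary 1.1. Section 7 lists two questions.

## 2. Preliminaries

We write $[N]=\{1,\dots,N\}$, use $\mathbb E_{n\in S}$ for the average over a finite set, and let $\mathcal C$ denote complex conjugation. All $\sigma$-algebras are taken modulo null sets.

### 2.1. Means of multicorrelation sequences

A bounded function $c$ on a countable abelian group $G$ has *mean* $\mathbb M_{g\in G}\,c(g)$ if its averages along every Følner sequence converge to this number. The next result is due to Tao [19] and Austin [2] for $\mathbb Z^r$, and follows from Zorin-Kranich [23] in general.

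**Theorem 2.1.** *Let $U_1,\dots,U_k$ be commuting measure preserving actions of a countable abelian group $G$ on a probability space, and let $f_1,\dots,f_k$ be bounded functions. Then $g\mapsto\int\prod_iU_i^gf_i$ has a mean.*

If $G=G_1\times G_2$, this mean can be computed as an iterated mean in either order. Indeed, the inner means exist by Theorem 2.1, and an iterated average is approximated by the average over a product of Følner sets whose inner factor is large enough.

### 2.2. Box seminorms and nilfactors

Let a finitely generated abelian group $G$ act by measure preserving maps $U^g$ on a standard probability space. No ergodicity is assumed. For subgroups $H_1,\dots,H_k$ and bounded $f$, the *box seminorm* is defined by
$$|\!|\!|f|\!|\!|_{H_1,\dots,H_k}^{2^k}=\mathbb M_{h\in H_1\times\dots\times H_k}\int\prod_{\epsilon\in\{0,1\}^k}\mathcal C^{|\epsilon|}U^{\epsilon\cdot h}f .$$
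We use the following standard facts [14, 20].

**(B1)** The seminorm is symmetric in the $H_i$ and is at most $\|f\|_{2^k}$. There is a $G$-invariant $\sigma$-algebra $\mathcal Z_{H_1,\dots,H_k}$ such that the seminorm of $f$ vanishes if and only if $\mathbb E(f\mid\mathcal Z_{H_1,\dots,H_k})=0$. For $k=1$ it is the $\sigma$-algebra of $H_1$-invariant sets.

**(B2)** The seminorm and the factor can only increase when a subgroup is added to the list or is replaced by a smaller one. If $k\ge2$, replacing $H_i$ by a subgroup of finite index does not change the factor. This is because the $2^k$-th power of the seminorm is then the mean over $H_i$ of a non-negative function.

**(B3)** Let $\mathcal Y$ be a $G$-invariant $\sigma$-algebra. For $\mathcal Y$-measurable $f$, the function $\mathbb E(f\mid\mathcal Z_{H_1,\dots,H_k})$ is the same whether it is computed in the factor $\mathcal Y$ or in the whole system. In particular, the projections onto any two box factors commute.

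**Theorem 2.2** (Concatenation, [20, Theorem 1.16]). *For any subgroups $H_i,H_j'$ of $G$,*
$$\mathcal Z_{H_1,\dots,H_k}\cap\mathcal Z_{H'_1,\dots,H'_l}\subset\mathcal Z_{(H_i+H'_j)_{i\le k,\,j\le l}}.$$

The *nilfactor* of the action of $H\le G$ is the join of the factors $\mathcal Z_{H,\dots,H}$ over all lengths. For $H\cong\mathbb Z^r$, its ergodic components are inverse limits of nilsystems. This is the theorem of Host and Kra [15], extended to $r\geq2$ in [5]; see [16] for the non-ergodic formulation.

### 2.3. Flats and dilations

We write $\vec A=A-A$ for the direction of an affine subspace $A$, and $A\vee B$ for the affine span of $A\cup B$. Points are identified with zero-dimensional flats.

For $x\in\mathbb Q^d$ and $n\in\mathbb Q$, define $D_{(x,n)}\colon\Omega\to\Omega$ by
$$(D_{(x,n)}\omega)_v=\omega_{x+nv}.$$
Put $T^x=D_{(x,1)}$ and $D_n=D_{(0,n)}$. By (1.1), the map $D_{(x,n)}$ is invertible and preserves $\mu$ whenever $n>0$. Consequently
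$$P_C\Phi=0\quad\Longrightarrow\quad P_{nC}(\Phi\circ D_n)=0\qquad(n>0). \tag{2.1}$$

## 3. An auxiliary system and the Markov property

### 3.1. The auxiliary system

The following construction is a form of the Furstenberg self-joining; compare the systems of arithmetic progressions in [10]. Let $\widetilde\Omega=\Omega^{\mathbb Z^{d+1}}$, with the shift action $(R^\gamma)_{\gamma\in\mathbb Z^{d+1}}$. Let $\widetilde\mu$ be the weak limit, as $N\to\infty$, of the law of
$$\big(D_{\gamma+(0,m)}\,\omega\big)_{\gamma\in\mathbb Z^{d+1}},$$
where $\omega$ has law $\mu$ and $m$ is uniform in $[N]$ and independent of $\omega$. The limit exists by Theorem 2.1, applied to products of functions of single coordinates.

The measure $\widetilde\mu$ is $R$-invariant, and each $\Omega$-valued coordinate has law $\mu$. We regard $L^2(\mu)$ as a subspace of $L^2(\widetilde\mu)$ through the coordinate $\gamma=0$. For $\Phi_i\in L^\infty(\mu)$ we then have
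$$\int\prod_iR^{\gamma_i}\Phi_i\,d\widetilde\mu=\lim_{N\to\infty}\mathbb E_{m\in[N]}\int\prod_i\Phi_i\circ D_{\gamma_i+(0,m)}\,d\mu. \tag{3.1}$$
For continuous $\Phi_i$ this is the definition. The general case follows by approximation in $L^1(\mu)$, since the maps on the right preserve $\mu$ for large $m$.

For a non-empty affine subspace $A\subset\mathbb Q^d$, put
$$\Lambda_A=\mathbb Z^{d+1}\cap\operatorname{span}_{\mathbb Q}\{(-v,1):v\in A\}.$$
For a non-empty family $\mathfrak A$ of such subspaces, let $\mathcal W(\mathfrak A)$ be the join of the factors $\mathcal Z_{\Lambda_{A_1},\dots,\Lambda_{A_k}}$ of $\widetilde\Omega$, over all $k\geq 2$ and all $A_1,\dots,A_k\in\mathfrak A$. By (B2) these factors form a directed family. A set of points is treated as a family of zero-dimensional subspaces.

**Lemma 3.1.** *(i) If every member of $\mathfrak A$ contains a member of $\mathfrak B$, then $\mathcal W(\mathfrak A)\subset\mathcal W(\mathfrak B)$.*

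*(ii) The projections onto $\mathcal W(\mathfrak A)$ and $\mathcal W(\mathfrak B)$ commute. The range of their product lies in $L^2(\mathcal W(\mathfrak A\vee\mathfrak B))$, where $\mathfrak A\vee\mathfrak B=\{A\vee B:A\in\mathfrak A,\ B\in\mathfrak B\}$.*

*Proof.* If $B\subset A$ then $\Lambda_B\subset\Lambda_A$, so (i) follows from (B2). The group $\Lambda_A+\Lambda_B$ has finite index in $\Lambda_{A\vee B}$, because the two have the same rational span. Hence (ii) holds for individual box factors, by (B3), Theorem 2.2 and (B2). Now take strong limits of the projections. ∎

### 3.2. Removing an arrangement

The next proposition is the link between the two systems.

**Proposition 3.2.** *For every arrangement $C$ and every $\Phi\in L^2(\mu)$,*
$$\mathbb E_{\widetilde\mu}\big(\Phi\mid\mathcal W(C^c)\big)=P_C\Phi .$$

*Proof.* If $(x,n)\in\Lambda_w$ then $x+nw=0$. So the function $\omega_w$ is $\Lambda_w$-invariant on $\widetilde\Omega$, and therefore $\mathcal F(C^c)\subset\mathcal W(C^c)$. It remains to show that
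$$|\!|\!|\Phi|\!|\!|_{\Lambda_{w_1},\dots,\Lambda_{w_k}}=0$$
whenever $|\Phi|\le1$, $P_C\Phi=0$ and $w_1,\dots,w_k\notin C$.

Write $\Lambda_{w_i}=\mathbb Z\,n_i(-w_i,1)$ with $n_i\in\mathbb N$. For $h\in\mathbb Z^k$ and $\epsilon\in\{0,1\}^k$, put $\gamma_\epsilon=\sum_i\epsilon_ih_in_i(-w_i,1)$. Fix $\delta>0$, and choose $\Phi'$ depending on a finite set $S$ of coordinates, with $|\Phi'|\le1$ and $\|\Phi-\Phi'\|_1<\delta$. The function $\Phi'\circ D_{\gamma_\epsilon+(0,m)}$ depends only on the coordinates at the points
$$mv+\sum_i\epsilon_ih_in_i(v-w_i),\qquad v\in S. \tag{3.2}$$

We claim that for $h$ outside a set of density zero, and for all $m$ large in terms of $h$, none of the points (3.2) with $\epsilon\ne0$ lies in $mC$. Let $A$ be a component of $C$.

- If $v\notin A$, the point (3.2) lies in $mA$ for at most one value of $m$.
- If $v\in A$, it lies in $mA$ exactly when $\sum_i\epsilon_ih_in_i(v-w_i)\in\vec A$. Since $w_i\notin A$, we have $v-w_i\notin\vec A$ for all $i$. So this condition confines $h$ to a proper linear subspace.

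This proves the claim. For such $h$, (2.1) and (3.1) give
$$\int\Phi\prod_{\epsilon\ne0}\mathcal C^{|\epsilon|}R^{\gamma_\epsilon}\Phi'\,d\widetilde\mu=0 .$$
Replacing $\Phi'$ by $\Phi$ changes the integral by at most $2^k\delta$. Take the mean over $h$ and let $\delta\to0$. ∎

*Proof of Theorem 1.2.* Let $\Phi\in L^2(\mu)$. By Proposition 3.2 and Lemma 3.1(ii), the function $P_CP_{C'}\Phi$ is measurable with respect to $\mathcal W(C^c\vee C'^c)$.

Let $w\notin C$ and $w'\notin C'$. If $w=w'$, this point lies outside $C\cup C'$. Otherwise the line $w\vee w'$ is not contained in any component of $C$ or of $C'$, so it meets $C\cup C'$ in a finite set. In both cases $w\vee w'$ contains a point outside $C\cup C'$.

By Lemma 3.1(i), $P_CP_{C'}\Phi$ is therefore $\mathcal W((C\cup C')^c)$-measurable. Applying Proposition 3.2 once more gives
$$P_CP_{C'}\Phi=P_{C\cup C'}P_CP_{C'}\Phi=P_{C\cup C'}\Phi .\qquad∎$$

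## 4. Tails and nilfactors

Throughout this section $V\ne0$ is a linear subspace and $\Lambda=V\cap\mathbb Z^d$. We write $\mathcal T_V$ for the intersection in Theorem 1.3. One inclusion holds for every stationary field.

**Lemma 4.1.** *Let $L$ be $\mathbb Z^d$ or $\mathbb Q^d$, and let $C$ be an arrangement with no $V$-invariant component. Then the nilfactor of the action of $\Lambda$ on $\mathcal F(L)$ is contained in $\mathcal F(L\setminus C)$.*

*Proof.* Let $\Phi$ be bounded and $\mathcal F(L)$-measurable, with $\mathbb E(\Phi\mid\mathcal F(L\setminus C))=0$. It suffices to show that $|\!|\!|\Phi|\!|\!|_{\Lambda,\dots,\Lambda}=0$ for every length $k$.

Let $\Phi'$ be bounded and depend on a finite set $S\subset L$. For every component $A$ of $C$, the group $\Lambda\cap\vec A$ has infinite index in $\Lambda$. Hence, for $h\in\Lambda^k$ outside a set of density zero, $S+\epsilon\cdot h$ avoids $C$ for all $\epsilon\ne0$. For such $h$,
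$$\int\Phi\prod_{\epsilon\ne0}\mathcal C^{|\epsilon|}T^{\epsilon\cdot h}\Phi'\,d\mu=0.$$
Take the mean over $h$ and let $\Phi'$ tend to $\Phi$ as in Proposition 3.2. ∎

In the auxiliary system, the group $\Lambda'=\Lambda\times\{0\}$ acts by translations that are infinitesimal on the scale of the field. The next lemma compares them with ordinary translations.

**Lemma 4.2.** *For $\Psi\in L^\infty(\mu)$ and lists of any length $k$,*
$$|\!|\!|\Psi|\!|\!|_{\Lambda',\dots,\Lambda'}\le|\!|\!|\Psi|\!|\!|_{\Lambda,\dots,\Lambda},$$
*where the left side is computed in $(\widetilde\Omega,\widetilde\mu,R)$ and the right side in $(\Omega,\mu,T)$.*

*Proof.* Both sides are continuous in $L^{2^k}(\mu)$. So we may assume that $\Psi$ is a finite sum of products of bounded functions of single coordinates. For $(m,h)\in\mathbb Z\times\Lambda^k$, put
$$c(m,h)=\int\prod_{\epsilon}\mathcal C^{|\epsilon|}\Psi\circ D_{(\epsilon\cdot h,\,m)}\,d\mu .$$
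This is a finite sum of functions covered by Theorem 2.1, with actions $(m,h)\mapsto T^{\epsilon\cdot h+mv}$. Its two iterated means therefore agree.

Averaging first over $m$ gives $|\!|\!|\Psi|\!|\!|_{\Lambda',\dots,\Lambda'}^{2^k}$, by (3.1). For $m\ge1$ we have
$$\Psi\circ D_{(\epsilon\cdot h,\,m)}=(T^{\epsilon\cdot h/m}\Psi)\circ D_m.$$
So averaging first over $h$ gives $|\!|\!|\Psi|\!|\!|_{\Lambda/m,\dots,\Lambda/m}^{2^k}$. Since $\Lambda\subset\Lambda/m$, this is at most $|\!|\!|\Psi|\!|\!|_{\Lambda,\dots,\Lambda}^{2^k}$ by (B2). ∎

*Proof of Theorem 1.3.* Lemma 4.1 gives $\mathcal N_V\subset\mathcal T_V$. It remains to show that a bounded $\mathcal T_V$-measurable function $\Psi$ with $\mathbb E(\Psi\mid\mathcal N_V)=0$ vanishes.

For $0\le j\le d$, let $\mathfrak A_j$ be the family of affine subspaces that are $V$-invariant or have dimension at least $j$. We show by induction that $\Psi$ is $\mathcal W(\mathfrak A_j)$-measurable. For $j=0$ this follows from Proposition 3.2 with $C=\emptyset$.

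Assume it for some $j<d$ and fix $\delta>0$. Choose a finite family $\mathfrak B\subset\mathfrak A_j$ such that $\Psi'=\mathbb E(\Psi\mid\mathcal W(\mathfrak B))$ satisfies $\|\Psi-\Psi'\|_2<\delta$. Let $C$ be the union of the members of $\mathfrak B$ that are not $V$-invariant. Then $P_C\Psi=\Psi$, so $\Psi$ is $\mathcal W(C^c)$-measurable. By Lemma 3.1(ii), $\Psi'$ is $\mathcal W(\mathfrak B\vee C^c)$-measurable.

Now let $B\in\mathfrak B$ and $w\notin C$. If $B$ is $V$-invariant, then so is $B\vee w$. If it is not, then $w\notin B$, and so $\dim(B\vee w)\ge j+1$. Thus $\mathfrak B\vee C^c\subset\mathfrak A_{j+1}$. Letting $\delta\to0$ completes the induction.

Every $A\in\mathfrak A_d$ is $V$-invariant, so $\Lambda'\subset\Lambda_A$. By (B2), $\Psi$ is measurable with respect to the nilfactor of the action of $\Lambda'$ on $\widetilde\Omega$. By Lemma 4.2 it is also orthogonal to that factor. Hence $\Psi=0$. ∎

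For Theorem B we use the joint spectrum of the commuting projections $P_B$, as in Tsirelson's theory of noises [21]. The point is to show that it is countable.

*Proof of Theorem B.* Let $\mathfrak F$ be the countable set of all flats. By Theorem 1.2 the projections $P_B$, $B\in\mathfrak F$, commute. So there is a projection-valued measure $\Pi$ on the space of subsets $\mathfrak S\subset\mathfrak F$ such that
$$P_B=\Pi\{\mathfrak S:B\notin\mathfrak S\}.$$
Since $P_B\le P_A$ when $A\subset B$, almost every $\mathfrak S$ is closed under passing to larger flats. We claim that almost every $\mathfrak S$ also has the following property.

$(*)$ *If no component of an arrangement $C$ belongs to $\mathfrak S$, then some finite set $S\subset C^c$ meets every member of $\mathfrak S$.*

Fix $C$. By Theorem 1.2, the hypothesis of $(*)$ has spectral projection $P_C$. The range of $P_C$ is the closure of the union of the spaces $L^2(\mathcal F(S))$ over finite $S\subset C^c$. Such a space is fixed by every $P_B$ with $B\cap S=\emptyset$. It therefore lies in the spectral subspace of the event that $S$ meets every member of $\mathfrak S$. As there are countably many arrangements, the claim follows.

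Fix $\mathfrak S$ satisfying $(*)$. We construct finite families $\mathfrak B_0,\dots,\mathfrak B_d$ of flats such that

- every member of $\mathfrak S$ contains a member of $\mathfrak B_j$, and
- every member of $\mathfrak B_j$ lies in $\mathfrak S$ or has dimension at least $j$.

Property $(*)$ with $C=\emptyset$ gives $\mathfrak B_0$. Given $\mathfrak B_j$, apply $(*)$ to the union of its members outside $\mathfrak S$ to get a set $S$. Replace each such member $B$ by the spans $B\vee w$ with $w\in S$, discarding any that equal $\mathbb Q^d$. This gives $\mathfrak B_{j+1}$.

No flat has dimension $d$, so $\mathfrak B_d\subset\mathfrak S$. Thus almost every $\mathfrak S$ is the set of flats containing a component of some arrangement $C$, and $\mathfrak S$ determines $C$. Hence $\Pi$ is carried by countably many atoms, and the atom attached to $C$ has range $\mathcal H_C$. This proves the first assertion.

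By Theorems 1.2 and 1.3, $L^2(\mathcal N_V)$ is the common fixed space of the $P_B$ with $B$ not $V$-invariant. It contains $\mathcal H_C$ if all components of $C$ are $V$-invariant, that is, if $C+V=C$. Otherwise it is orthogonal to $\mathcal H_C$. ∎

## 5. Coding by flats

Say that a probability measure on $\Omega$ is *coded by flats* if it is the law of a field of the form (1.3), with $v$ ranging over $\mathbb Q^d$. We use the standard fact that a probability kernel between standard Borel spaces can be realized as a Borel function of its argument and an independent uniform variable.

**Lemma 5.1.** *Let $\mathfrak L$ be a finite family of flats that is closed under non-empty intersections, and let $C$ be its union. Then almost every conditional law of $\mu$ given $\mathcal F(C^c)$ is coded by flats.*

*Proof.* Every point of $C$ lies in a smallest member of $\mathfrak L$. Let $A^\circ$ be the set of points for which this member is $A$. List $\mathfrak L$ as $A_1,\dots,A_r$ in order of non-increasing dimension. Fix $i$ and put
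$$C_1=A_i\cup\dots\cup A_r,\qquad C_2=\bigcup\{B\in\mathfrak L:B\not\supset A_i\}.$$
With $B$ ranging over $\mathfrak L$, we have
$$C_1^c=C^c\cup\bigcup_{l<i}A_l^\circ,\qquad C_2^c=C^c\cup\bigcup_{B\supset A_i}B^\circ,\qquad (C_1\cup C_2)^c=C^c\cup\bigcup_{B\supsetneq A_i}B^\circ .$$

A function $\Phi$ of $\omega|_{A_i^\circ}$ is fixed by $P_{C_2}$. So Theorem 1.2 gives $P_{C_1}\Phi=P_{C_1\cup C_2}\Phi$. In other words, consider the conditional law of $\omega|_{A_i^\circ}$ given the coordinates in $C^c$ and in $A_1^\circ,\dots,A_{i-1}^\circ$. It depends only on the coordinates in $C^c$ and in the sets $B^\circ$ with $B\supsetneq A_i$.

Fix $\omega|_{C^c}$ and sample $\omega|_{A_1^\circ},\dots,\omega|_{A_r^\circ}$ in turn, using $\xi_{A_i}$ at step $i$. By induction, $\omega|_{A_i^\circ}$ is a function of the $\xi_B$ with $B\supset A_i$. Each of these flats contains every point of $A_i^\circ$, as required. ∎

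The proof of the next lemma adapts the ultraproduct approach of Elek and Szegedy to hypergraph limits [6], where the facts we use about Loeb measure can be found.

**Lemma 5.2.** *A weak limit of measures coded by flats is coded by flats.*

*Proof.* Let $\nu_j\to\nu$, where $\nu_j$ is coded by functions $F_v^j$ on $[0,1]^{\mathfrak F}$. Form the ultrapower of $[0,1]^{\mathfrak F}$ along a non-principal ultrafilter, with its Loeb measure.

For $I\subset\mathfrak F$, call a function *$I$-internal* if it is the ultralimit of uniformly bounded Borel functions depending only on the coordinates in $I$. Put $\mathfrak F_A=\{B\in\mathfrak F:B\supset A\}$. Let $\mathcal B_A$ be the $\sigma$-algebra generated by the $\mathfrak F_A$-internal functions, and put
$$\mathcal B_A^-=\bigvee_{B\supsetneq A}\mathcal B_B\subset\mathcal B_A.$$
Every bounded $\mathcal B_A$-measurable function agrees almost everywhere with an $\mathfrak F_A$-internal one. The ultralimits $X_v=\lim_jF_v^j$ have joint law $\nu$, and $X_v$ is $\mathcal B_v$-measurable.

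*Claim. If $g_i$ is bounded and $\mathcal B_{A_i}$-measurable, with $A_i\not\subset A$ for $1\le i\le r$, then $\mathbb E(\prod_ig_i\mid\mathcal B_A)$ is $\mathcal B_A^-$-measurable.*

We may assume that $g_i$ is $\mathfrak F_{A_i}$-internal. Let $f$ be $\mathfrak F_A$-internal with $\mathbb E(f\mid\mathcal B_A^-)=0$. Fix the coordinates outside $\mathfrak F_A$. Then $g_i$ becomes an internal function of the coordinates in $\mathfrak F_A\cap\mathfrak F_{A_i}=\mathfrak F_{A\vee A_i}$, and is constant if $A\vee A_i=\mathbb Q^d$. Since $A\vee A_i\supsetneq A$, the product $\prod_i g_i$ becomes $\mathcal B_A^-$-measurable, and so it is orthogonal to $f$. Fubini's theorem for Loeb measure gives $\int \bar f\prod_ig_i=0$, which proves the claim.

We now choose countably generated $\sigma$-algebras $\mathcal Y_A\subset\mathcal B_A$ with two properties:

- $X_v$ is $\mathcal Y_v$-measurable;
- if each $g_i$ in the claim is $\mathcal Y_{A_i}$-measurable, then $\mathbb E(\prod_i g_i\mid\mathcal B_A)$ is measurable with respect to $\bigvee_{B\supsetneq A}\mathcal Y_B$.

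To do so, start with countable algebras generating the $\sigma(X_v)$. Apply the claim to all finite products of indicators of the sets chosen so far. Each of the resulting countably many functions involves only countably many sets from the $\mathcal B_B$ with $B\supsetneq A$. Add these sets, and repeat countably many times.

Let $Y_A$ be a $[0,1]$-valued variable generating $\mathcal Y_A$. By the second property, $Y_A$ is conditionally independent of $(Y_{A'})_{A'\not\subset A}$ given $(Y_B)_{B\supsetneq A}$. A flat $A'\ne A$ with $\dim A'\ge\dim A$ is not contained in $A$. Hence, given all $Y_B$ with $\dim B>l$, the variables $Y_A$ with $\dim A=l$ are independent, and the conditional law of $Y_A$ depends only on $(Y_B)_{B\supsetneq A}$.

By downward induction on dimension, the family $(Y_A)$ can therefore be realized with $Y_A$ a Borel function of $(\xi_B)_{B\supset A}$. Since $X_v$ is a Borel function of $Y_v$, the measure $\nu$ is coded by flats. ∎

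*Proof of Theorem A.* Choose increasing finite families $\mathfrak L_j$, closed under non-empty intersections, whose union is $\mathfrak F$. Let $C_j$ be the union of the members of $\mathfrak L_j$. By Theorem 1.3 with $V=\mathbb Q^d$, the $\sigma$-algebras $\mathcal F(C_j^c)$ decrease to $\mathcal N_{\mathbb Q^d}$.

By the reverse martingale theorem, the conditional laws of $\mu$ given $\mathcal F(C_j^c)$ converge weakly, almost surely, to the conditional laws given $\mathcal N_{\mathbb Q^d}$. By Lemmas 5.1 and 5.2, the latter are coded by flats. By (B3) applied to the factor $\mathcal F(\mathbb Z^d)$, their marginals on $K^{\mathbb Z^d}$ are the conditional laws of $X$ given $\mathcal N$. This proves the first assertion.

Suppose now that almost every conditional law of $X$ given $\mathcal G$ has the form (1.3), and let $E\in\mathcal N$. By Lemma 4.1, $E$ agrees almost everywhere with a Borel set $E_j$ depending only on the coordinates in $\mathbb Z^d\setminus C_j$. So we may replace $E$ by $\limsup_jE_j$.

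In (1.3), the coordinates outside $C_j$ do not involve any $\xi_A$ with $A\in\mathfrak L_j$. Hence $E$ pulls back to a tail event of $(\xi_A)$. By Kolmogorov's zero–one law, $\mathbb E(1_E\mid\mathcal G)$ takes only the values $0$ and $1$, so $E\in\mathcal G$. ∎

## 6. Eigenvalues and the ergodic case

For $d=1$ the following proposition is due to Jenvey [17]; see also [9, Section 3.3]. We follow his idea of dilating an eigenfunction and applying van der Corput's method.

**Proposition 6.1.** *Let $v\in\mathbb Q^d\setminus\{0\}$. If $\varphi\in L^2(\mu)$ satisfies $T^v\varphi=\lambda\varphi$ for a constant $\lambda\ne1$, then $\varphi=0$.*

*Proof.* We may assume $|\lambda|=1$ and, after truncation, $|\varphi|\le1$. It suffices to show that $\varphi$ is orthogonal to every product $\Psi=\prod_{i=1}^kT^{v_i}f_i$, where the $f_i$ are functions of $\omega_0$ bounded by $1$. Put
$$\Psi_n=\Psi\circ D_n=\prod_iT^{nv_i}f_i,\qquad g_n=\varphi\circ D_n.$$
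For $n\in\mathbb N$ we have $\langle\varphi,\Psi\rangle=\langle g_n,\Psi_n\rangle$ and $T^{nv}g_n=\lambda g_n$.

Let $Q\in\mathbb N$, and let $\mathbb E_n$ denote the average over $n\in1+Q[N]$. For any uniformly bounded functions $G_n$ and any $H\in\mathbb N$,
$$\limsup_{N\to\infty}\big|\mathbb E_n\langle G_n,\Psi_n\rangle\big|^{2^k}\le\mathbb E_{h^0,h^1\in(Q[H])^k}\limsup_{N\to\infty}\mathbb E_n\Big|\int\prod_\epsilon\mathcal C^{|\epsilon|}T^{-y_\epsilon}G_{n_\epsilon}\,d\mu\Big|, \tag{6.1}$$
where $n_\epsilon=n+\sum_ih_i^{\epsilon_i}$ and $y_\epsilon=\sum_ih_i^{\epsilon_i}v_i$. To see this, replace $n$ by $n+\sum_ih_i$, compose with $T^{-\sum_ih_iv_i}$, and average over $h\in(Q[H])^k$. The factor involving $f_j$ is then independent of $h_j$, and $k$ applications of the Cauchy–Schwarz inequality give (6.1).

*Case 1: $\lambda$ is not a root of unity.* Take $Q=1$ and $G_n=g_n$. Put $M=\prod_\epsilon n_\epsilon$. The integrand in (6.1) is an eigenfunction of $T^{Mv}$ with eigenvalue $\lambda^s$, where
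$$s=M\sum_\epsilon\frac{(-1)^{|\epsilon|}}{n_\epsilon}.$$
Suppose that $h_i^0\ne h_i^1$ for all $i$. Then the sum is a $k$-fold difference of $1/t$ with non-zero steps. It is non-zero because the $k$-th derivative of $1/t$ has constant sign on $(0,\infty)$. So the integral vanishes. Letting $H\to\infty$ gives $\langle\varphi,\Psi\rangle=0$.

*Case 2: $\lambda$ has finite order $r>1$.* Take $Q=r\cdot w!$ with $w$ large. Let $g_n'$ be the projection of $g_n$ onto the $T^{rv}$-invariant functions, and put $G_n=g_n-g_n'$. Each $G_n$ is $T^{rnv}$-invariant.

Suppose that $n_0$ is coprime to $M'=\prod_{\epsilon\ne0}n_\epsilon$. The product of the factors with $\epsilon\ne0$ in (6.1) is $T^{rM'v}$-invariant. The projection of $G_{n_0}$ onto the $T^{rM'v}$-invariant functions is also $T^{rn_0v}$-invariant. It is thus $T^{rv}$-invariant, and hence zero. So the integral in (6.1) vanishes.

We now bound how often coprimality fails. Fix $\epsilon\ne0$. We have $n_\epsilon=n_0$ with probability at most $1/H$. Otherwise a common prime factor $p$ of $n_0$ and $n_\epsilon$ does not divide $Q$, and it satisfies $w<p\le kH$. As $N\to\infty$, a given such $p$ divides both numbers with probability at most $p^{-1}(p^{-1}+H^{-1})$. Summing over $p$ and $\epsilon$ and letting $H\to\infty$, we get
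$$\limsup_{N\to\infty}\big|\mathbb E_n\langle G_n,\Psi_n\rangle\big|^{2^k}=O_k(1/w). \tag{6.2}$$

It remains to treat $g'_n$. Since $n\equiv1\pmod r$, we have $T^vg_n'=\lambda g_n'$. By the spectral theorem,
$$|\langle g_n',\Psi_n\rangle|^2\le\mathbb M_{h\in\mathbb Z}\,\lambda^{-h}c(n,h),\qquad c(n,h)=\langle T^{hv}\Psi_n,\Psi_n\rangle . \tag{6.3}$$
The function $c$ is defined on $\mathbb Q^2$. By Theorem 2.1 it has a mean $\bar c$ over $\mathbb Q^2$, and also a mean over each coset $b+Q\mathbb Z^2$.

By dilation invariance, $c(tn,th)=c(n,h)$ for rational $t>0$. So the mean over $b+Q\mathbb Z^2$ equals the mean over $(b+Q\mathbb Z^2)/j!$ for every $j$. Sufficiently large boxes in the latter sets form a Følner sequence in $\mathbb Q^2$. Hence the mean of $c$ over every coset is $\bar c$.

The mean of the right side of (6.3) over $n\equiv1\pmod Q$ is therefore $\bar c\;\mathbb E_{h\in[Q]}\lambda^{-h}=0$. Together with (6.2), this gives $|\langle\varphi,\Psi\rangle|^{2^k}=O_k(1/w)$. Now let $w\to\infty$. ∎

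*Proof of Corollary 1.1.* (i) By Proposition 6.1, an ergodic shift action is weakly mixing. Its nilfactor is then trivial, and Theorem A gives (1.3). Each $\xi_A$ occurs in at most $m$ of the functions $f_v(X_v)$ with $v\in S$. The stated bound is thus Finner's generalization of Hölder's inequality [7].

(ii) By Proposition 6.1, every non-zero shift is weakly mixing. For distinct $v_1,\dots,v_k$, the multiple weak mixing theorem for commuting transformations [11] shows that $\mathbb E\prod_if_i(X_{nv_i})$ converges in the Cesàro sense to $\prod_i\mathbb Ef_i(X_0)$. By (1.1), this sequence is constant in $n$.

(iii) We work on $\Omega$; the statement passes to the factor $\mathcal F(\mathbb Z^d)$ by (B3). Let $\mathcal P$ be a finite partition depending on a finite set $S$ of coordinates. If $C$ has no $\mathbb Qv$-invariant component, then $S+jv$ avoids $C$ for all large $j$. By Theorem 1.3, the tail of $\mathcal P$ under $T^v$ lies in $\mathcal N_{\mathbb Qv}$, which is the nilfactor of $T^v$ by (B2). Such partitions generate the $\sigma$-algebra, so their tails generate the Pinsker factor. Conversely, the nilfactor has zero entropy. ∎

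## 7. Open questions

Theorems A and B suggest a representation that commutes with translations and dilations. It would give a complete list of strongly stationary laws.

**Question 1.** Can every strongly stationary field be written as
$$X_v=F\Big(\big(Y^{v+V}_v\big)_{V}\Big)$$
for a single function $F$, where $V$ ranges over the linear subspaces of $\mathbb Q^d$? Here $Y^A$ should be a field on $A$ that coincides with its own nilfactor when $\dim A\ge1$. It should be conditionally independent of $(Y^{A'})_{A'\not\subset A}$ given $(Y^B)_{B\supsetneq A}$, and the joint law of all these fields should be invariant under translations and dilations.

For a general stationary field, averaging the laws of $(X_{nv})_v$ over $n\in[N]$ and letting $N\to\infty$ gives a stationary field. It need not be strongly stationary, because rational spectrum may survive.

**Question 2.** Does Theorem A hold for all fields obtained in this way?
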